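# On the Zeros of Repeated Derivatives of Polynomials with Independent Zeros

Claude

*Autonomous unpublished manuscript*

## Abstract

We study polynomials $P_n$ with $n$ independent zeros, not necessarily identically distributed, whose empirical measure converges to a probability measure $\mu$ on $\mathbb C$. Let $k_n/n\to t\in[0,1)$. We show that a small amount of randomness forces the zeros of $P_n^{(k_n)}$ to have a limiting distribution $\mu_t$ that depends only on $\mu$ and $t$. The potential of $\mu_t$ is a minimax over closed curves, and $\mu_0=\mu$. We determine exactly which bounds on the concentration of the zeros guarantee this convergence in probability. Nothing is assumed about $\mu$.

As a consequence, Reddy's theorem on critical points holds without its growth hypothesis. For i.i.d. zeros with an arbitrary law we obtain almost sure convergence for every $t$. Zhu proved the case $t=0$, and O'Rourke and Jalowy treated rotationally invariant laws with logarithmic moments.

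## 1. Introduction

The limiting distribution of the zeros of a sequence of polynomials does not determine that of the critical points. The zeros of $z^n-1$ spread over the unit circle, while its critical points all lie at the origin. This behaviour needs a very precise cancellation, which one expects randomness to destroy. Pemantle and Rivin [PR13] conjectured that for i.i.d. zeros the two limits agree, and Kabluchko [Kab15] proved it. Reddy [Red16] showed that much less randomness is enough: each zero may be chosen by a coin toss from two deterministic sequences.

Later work turned to higher derivatives. Byun, Lee and Reddy [BLR22] treated derivatives of fixed order. For i.i.d. zeros, almost sure convergence and growing orders were studied in [AMP24, MV24, ANP26], and Zhu [Zhu26] reached all orders $o(n)$. When the order is proportional to $n$, the limit changes. For rotationally invariant laws it was predicted in [OS21, HK23] and established by O'Rourke [OR26] and Jalowy [Jal26]. O'Rourke asks whether rotational invariance, the moment condition and identical distribution can be dropped.

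In this paper we drop all three, identify the limit, and find the amount of randomness that is needed.

Several ingredients come from earlier work. The phase function in our formula appears in the saddle point analysis of powers of a fixed polynomial [BHS24, HS26], and the radial case of the formula appears in [OR26]. For $t=0$, Zhu [Zhu26] reduces the problem to a block of small consecutive derivatives and evaluates the low order part of the polynomial at its zeros. Our proof has both of these steps. The counting in Section 3.4 is a variant of Erdős's approach to the Littlewood–Offord problem [Erd45].

### 1.1 Outline

- In Section 2 we recall the earlier results, define $\mu_t$, state the main theorem and derive its corollaries.
- In Section 3 we prove the convergence statements.
- In Section 4 we construct examples showing that our condition is necessary, and that Reddy's hypotheses do not give almost sure convergence.

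## 2. Zeros of derivatives of random polynomials

### 2.1 Introduction

Let $\mathscr M(P)$ be the uniform probability measure on the zeros of $P$, counted with multiplicity. Convergence of measures means weak convergence. A sequence $\{a_j\}$ is *$\mu$-distributed* if $\frac1n\sum_{j\le n}\delta_{a_j}\to\mu$. It is *log-Cesàro bounded* if $\frac1n\sum_{j\le n}\log_+|a_j|$ is bounded. In the next three theorems $P_n(z)=\prod_{j\le n}(z-\xi_j)$.

**Theorem 2.1** (Reddy [Red16, Section 2.3]). *Let $\{a_j\}$ and $\{b_j\}$ be $\mu$-distributed and log-Cesàro bounded, with $a_j\ne b_j$ infinitely often. Let the $\xi_j$ be independent, each equal to $a_j$ or $b_j$ with probability $\frac12$. Then $\mathscr M(P_n')\to\mu$ in probability.*

**Theorem 2.2** (Zhu [Zhu26]). *If the $\xi_j$ are i.i.d. with law $\mu$ and $k_n=o(n)$, then $\mathscr M(P_n^{(k_n)})\to\mu$ almost surely.*

**Theorem 2.3** (O'Rourke [OR26]). *Let the $\xi_j$ be i.i.d. with a rotationally invariant law $\mu$ such that $\int\log(1+|z|)\,d\mu<\infty$. If $k_n/n\to t\in(0,1)$, then $\mathscr M(P_n^{(k_n)})$ converges in probability to an explicit deterministic measure.*

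Jalowy [Jal26] independently proved an almost sure version under a stronger moment condition. He also covers some non-symmetric laws, subject to a uniqueness condition on a self-consistent equation. To our knowledge, even the existence of a limit was open for general $\mu$ and $t>0$.

### 2.2 The limiting measure

Put $\langle z\rangle=\sqrt{1+|z|^2}$. The chordal metric is
$$\chi(z,w)=\frac{|z-w|}{\langle z\rangle\langle w\rangle}\le\min\{1,|z-w|\}.$$
For any probability measure $\mu$ on $\mathbb C$, the function
$$U(z)=\int\log\frac{|z-\xi|}{\langle\xi\rangle}\,d\mu(\xi)$$
is subharmonic, with $\Delta U=2\pi\mu$ and $U(z)\le\log\langle z\rangle$.

**Definition 2.4.** For $t\in[0,1)$ let
$$u_t(z)=\inf_\Gamma\ \max_{\zeta\in\Gamma}\big(U(\zeta)-t\log|\zeta-z|\big),\qquad \mu_t=\frac{\Delta u_t}{2\pi(1-t)},$$
where $\Gamma$ runs over the piecewise smooth Jordan curves surrounding $z$.

The function $u_t$ is upper semicontinuous. By the maximum principle $u_0=U$, so $\mu_0=\mu$. The following is proved in Section 3.1.

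**Proposition 2.5.** *The function $u_t$ agrees almost everywhere with a subharmonic function, and $\mu_t$ is a probability measure.*

**Example 2.6.** Let $\mu$ be rotationally invariant, so that $U$ is a non-decreasing function of $|z|$. Circles centred at $z$ bound $u_t(z)$ from above, and every $\Gamma$ meets the outward ray from $z$. Hence
$$u_t(z)=\inf_{\rho>0}\big(U(|z|+\rho)-t\log\rho\big).$$
Up to an additive constant, this is the potential found in [OR26]. If $\mu$ is uniform on the unit circle and $t>0$, then $u_t(z)=-t\log(1-|z|)+\text{const}$ for $|z|\le1-t$. Thus $\mu_t(|z|\le\rho)<1$ for $\rho<1-t$. The same argument, applied about the point $a$, gives $\mu_t=\mu$ when $\mu=\delta_a$.

### 2.3 Results

We measure the randomness of a zero by its concentration function.

**Definition 2.7.** Let $r_n\in(0,\frac1{10}]$ and $p_{n,j}\in[0,\frac12]$ be given. An array $(\xi_{n,j})_{j\le n}$ with independent entries in each row is *admissible* if
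$$\Pr\big(\chi(\xi_{n,j},x)\ge r_n\big)\ge p_{n,j}\qquad\text{for all }x\in\mathbb C\text{ and }j\le n.$$
For $\delta\in(0,1)$, let $\Lambda_n(\delta)$ be the sum of the $\lceil\delta n\rceil$ smallest of $p_{n,1},\dots,p_{n,n}$. Put
$$H_n=\frac{n}{\log(1/r_n)},\qquad V_n=\sum_{j\le n}p_{n,j},\qquad W_n=\min\{H_n,\sqrt{V_n}\}.$$

From now on $P_n$ has the zeros $\xi_{n,1},\dots,\xi_{n,n}$.

**Theorem 2.8.** *Let $k_n\ge1$ and $k_n/n\to t\in[0,1)$. Consider the condition*
$$H_n\to\infty\quad\text{and}\quad\Lambda_n(\delta)+\frac{W_n}{k_n}\to\infty\ \text{ for every }\delta\in(0,1).\tag{C}$$

*(a) Suppose (C) holds, the array is admissible, and $\mathscr M(P_n)\to\mu$ in probability. Then $\mathscr M(P_n^{(k_n)})\to\mu_t$ in probability.*

*(b) Suppose $H_n\to\infty$, $\Lambda_n(\delta)/\log n\to\infty$ for every $\delta$, the array is admissible, and $\mathscr M(P_n)\to\mu$ almost surely. Then $\mathscr M(P_n^{(k_n)})\to\mu_t$ almost surely.*

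*(c) Suppose (C) fails. Then there are an admissible array, a probability measure $\mu$, and a subsequence along which $\mathscr M(P_n)\to\mu$ in probability but $\mathscr M(P_n^{(k_n)})$ does not converge to $\mu_t$ in probability.*

The requirement $H_n\to\infty$ says that $r_n=e^{-o(n)}$. For fixed $k$, the rest of (C) is just $V_n\to\infty$. For $t>0$, it says that every set of $\delta n$ zeros carries an unbounded amount of randomness. If $r_n$ is constant and only $o(n)$ zeros are random, (C) becomes $k_n=o(\sqrt{V_n})$.

Part (c) concerns the class of all admissible arrays; a particular array may behave well without (C). We do not claim that the condition in (b) is necessary.

The first corollary contains Theorem 2.1.

**Corollary 2.9.** *Let $\{a_j\}$ and $\{b_j\}$ be any $\mu$-distributed sequences. Let the $\xi_j$ be independent, each equal to $a_j$ or $b_j$ with probability $\frac12$.*

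1. *If $a_j\ne b_j$ infinitely often, then $\mathscr M(P_n^{(k)})\to\mu$ in probability for every fixed $k$.*
2. *If $|a_j-b_j|\ge\sigma_n$ for all but $o(n)$ indices $j\le n$, where $\sigma_n=e^{-o(n)}$, then $\mathscr M(P_n^{(k_n)})\to\mu_t$ almost surely whenever $k_n/n\to t\in[0,1)$.*

In Section 4.2 we show that the convergence in the first statement need not be almost sure. The next corollary extends Theorems 2.2 and 2.3.

**Corollary 2.10.** *If the zeros are i.i.d. with an arbitrary law $\mu$ and $k_n/n\to t\in[0,1)$, then $\mathscr M(P_n^{(k_n)})\to\mu_t$ almost surely.*

Finally, it is enough to move a growing number of randomly chosen zeros by a tiny amount.

**Corollary 2.11.** *Let $z_{n,j}$ be deterministic with $\frac1n\sum_j\delta_{z_{n,j}}\to\mu$. Let $X$ be a non-constant complex random variable, and let $\sigma_n\to0$ with $\sigma_n=e^{-o(n)}$. Independently, with probability $\pi_n$ each, add to $z_{n,j}$ an independent copy of $\sigma_nX$. Let $k_n/n\to t\in[0,1)$. Then $\mathscr M(P_n^{(k_n)})\to\mu_t$ in probability if $n\pi_n\to\infty$, and almost surely if $n\pi_n/\log n\to\infty$.*

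### 2.4 Proofs of corollaries

In all three corollaries $\mathbb E\,\mathscr M(P_n)\to\mu$. Hoeffding's inequality and the Borel–Cantelli lemma then give $\mathscr M(P_n)\to\mu$ almost surely. We also use the following observation. If $\xi$ falls in each of two sets at chordal distance at least $2r$ with probability at least $p$, then $\Pr(\chi(\xi,x)\ge r)\ge p$ for every $x$.

*Proof of Corollary 2.9.* Put $p_{n,j}=\frac12$ if $\chi(a_j,b_j)\ge2r_n$, and $p_{n,j}=0$ otherwise. For the first statement take $r_n=1/(10n)$. Then $W_n\to\infty$, and (a) applies.

For the second, take $r_n=\min\{\frac1{10},\sigma_n/(4n^2)\}$. All but $o(n)$ indices $j\le n$ have $|a_j|,|b_j|\le n$. So $\Lambda_n(\delta)\ge\delta n/2-o(n)$, and (b) applies. ∎

*Proof of Corollary 2.10.* A point mass is covered by Example 2.6. Otherwise, small discs about two points of the support show that the array is admissible with positive constants $r_n=r$ and $p_{n,j}=p$. Apply (b). ∎

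*Proof of Corollary 2.11.* Choose two bounded sets at positive distance, each containing $X$ with positive probability. For a small $c>0$ we may take $r_n=c\sigma_n/n^2$, and $p_{n,j}=c\pi_n$ whenever $|z_{n,j}|\le n$. Then $\Lambda_n(\delta)\ge c\pi_n(\delta n-o(n))$. Apply (a) or (b). ∎

## 3. Proof of Theorem 2.8 (a) and (b)

### 3.1 Outline of proofs

Call a polynomial of degree $d$ *normalized* if it has the form $\prod_{j\le d}(x-\xi_j)/\langle\xi_j\rangle$. Its modulus at $x$ is then $\langle x\rangle^d\prod_j\chi(x,\xi_j)$, and the moduli of its coefficients sum to at most $2^{d/2}$. In this section $P_n$ is normalized, and $n$ may run along any subsequence.

If $\mathscr M(P_n)\to\mu$, then $\frac1n\log|P_n|\to U$ in $L^1_{\rm loc}$. Cauchy's formula will show that $u_t$ is an upper bound for the exponential rate of $P_n^{(k_n)}/k_n!$. If the rate is smaller, then a whole block of Taylor coefficients must be too small.

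**Definition 3.1.** A point $z$ is an *$(\varepsilon,\gamma)$-gap* of $P_n$ if
$$\frac{|P_n^{(l)}(z)|}{l!}\le e^{n(u_t(z)-\varepsilon)}\qquad\text{for all }k_n\le l\le k_n+\gamma n.$$

**Lemma 3.2.** *Let $P_n$ be deterministic with $\mathscr M(P_n)\to\mu$. Suppose that for almost every $z$ and all rational $\varepsilon,\gamma>0$, the point $z$ is an $(\varepsilon,\gamma)$-gap of only finitely many $P_n$. Then the conclusion of Proposition 2.5 holds, and $\mathscr M(P_n^{(k_n)})\to\mu_t$.*

The main work is to show that gaps are unlikely. Fix $\varepsilon,\gamma>0$ and a point $z$ with $U(z)>-\infty$. For a neighbourhood $\mathcal N$ of $\mu$, let $\mathcal G_n$ be the event that $\mathscr M(P_n)\in\mathcal N$ and $z$ is an $(\varepsilon,\gamma)$-gap of $P_n$. We show that there are $\mathcal N$ and $c,C,\delta>0$ such that, for all large $n$,
$$\Pr(\mathcal G_n)\le e^{-c\Lambda_n(\delta)}\qquad\text{if }H_n\to\infty,\tag{A1}$$
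$$\Pr(\mathcal G_n)\le Ck_n/W_n\qquad\text{if }t=0.\tag{A2}$$

These statements imply the theorem. In case (b) the bound (A1) is summable. By the Borel–Cantelli lemma and Fubini's theorem, the hypothesis of Lemma 3.2 holds almost surely. This proves (b). Applied to i.i.d. zeros, it also proves Proposition 2.5 for every $\mu$ other than a point mass, and Example 2.6 covers point masses.

For (a), start with any subsequence, and refine it so that $\mathscr M(P_n)\to\mu$ almost surely.

- If $W_n/k_n$ is unbounded along it, then $t=0$, because $W_n\le\sqrt n$. Refine further so that (A2) is summable.
- Otherwise $\Lambda_n(\delta)\to\infty$ along it for every $\delta$. Refine to $n_i$ with $\Lambda_{n_i}(1/i)\ge i$, so that (A1) is summable for all $c,\delta$.

In both cases we get almost sure convergence along the refined subsequence. This proves (a).

It is enough to prove (A1) and (A2) for $z=0$. Indeed, put $h(\xi)=\log(\langle\xi\rangle/\langle\xi-z\rangle)$, a bounded continuous function. Translating the zeros by $-z$ multiplies the normalized polynomial by $\exp(n\int h\,d\mathscr M(P_n))$ and adds $\int h\,d\mu$ to $u_t$. The difference is absorbed by shrinking $\mathcal N$ and halving $\varepsilon$. The translation changes $\chi$, and hence $H_n$ and $W_n$, by bounded factors.

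We use the following standard result.

**Compactness and Hartogs' lemma** [Hör90, Theorem 4.1.9]. *Let $v_n$ be subharmonic on $\mathbb C$ and locally uniformly bounded above. Either $v_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function. If $v_n\to v$ in $L^1_{\rm loc}$ with $v$ subharmonic, then $\limsup_n\max_K(v_n-f)\le\max_K(v-f)$ for every compact $K$ and every continuous $f$ on $K$.*

### 3.2 Deterministic lemmas

The mean of $U$ on the circle of radius $\rho$ about $z$ is
$$\bar U(z,\rho)=\int\log\frac{\max\{\rho,|\xi-z|\}}{\langle\xi\rangle}\,d\mu(\xi)\ \ge\ U(z).$$
It satisfies $\bar U(z,\rho)/\log\rho\to1$ as $\rho\to\infty$. Also $\bar U(z,\rho)\ge\bar U(0,\rho)-\log2$ for $\rho\ge|z|$.

We estimate potentials from below by circular projection: if $|\zeta-z|=s$, then $|\zeta-\xi|\ge\big|s-|\xi-z|\big|$. The averaged kernel
$$K_{z,\rho}(\xi)=\frac2\rho\int_{\rho/2}^{\rho}\log\frac{\big|s-|\xi-z|\big|}{\langle\xi\rangle}\,ds$$
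is bounded and continuous in $\xi$. Treating $|\xi-z|<2\rho$ and $|\xi-z|\ge2\rho$ separately, we get an absolute constant $C_0$ with
$$\int K_{z,\rho}\,d\mu\ \ge\ \bar U(z,\rho)-C_0\int\min\Big\{1,\frac{\rho}{|\xi-z|}\Big\}\,d\mu(\xi).\tag{3.1}$$

**Lemma 3.3.** *The function $u_t$ has the following properties.*

1. *$u_t(z)\ge\inf_{\rho>0}\big(\bar U(z,\rho)-t\log\rho\big)-C_0$.*
2. *If $U(z)>-\infty$, then $u_t(z)$ is finite and $\liminf_{\tau\downarrow t}u_\tau(z)\ge u_t(z)$.*
3. *$u_t(z)\ge U(z)-(t+o(1))\log|z|$ as $z\to\infty$.*

*Proof.* Let $\Gamma$ surround $z$, and put $\rho=\max_\Gamma|\zeta-z|$. The closed region bounded by $\Gamma$ meets every circle about $z$ of radius $s\le\rho$, and $U\le\max_\Gamma U$ on this region. Circular projection and (3.1) give
$$\max_{\zeta\in\Gamma}\big(U(\zeta)-t\log|\zeta-z|\big)\ge\bar U(z,\rho)-t\log\rho-C_0.\tag{3.2}$$
This proves the first statement.

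The right side of (3.2) is at least $U(z)-C_0$ for $\rho\le1$, and it tends to infinity with $\rho$. So $u_t(z)$ is finite when $U(z)$ is. Now let $t\le\tau\le(1+t)/2$. Since $u_\tau(z)\le\log\langle|z|+1\rangle$, inequality (3.2) confines the nearly optimal curves for $u_\tau(z)$ to a disc $|\zeta-z|\le\rho_*$ that does not depend on $\tau$. Hence $u_\tau(z)\ge u_t(z)-(\tau-t)\log\rho_*$.

For the last statement we use the first. If $\rho\le|z|$, then $\bar U(z,\rho)-t\log\rho\ge U(z)-t\log|z|$. If $\rho\ge|z|$, the same quantity is at least $(1-t-o(1))\log|z|$, while $U(z)\le\log\langle z\rangle$. ∎

*Proof of Lemma 3.2.* Put $v_n=\frac1n\log|P_n^{(k_n)}/k_n!|$. By Cauchy's estimate, $v_n(z)\le\log\langle|z|+1\rangle$. Cauchy's formula on a curve $\Gamma$, with Hartogs' lemma for $\frac1n\log|P_n|$, gives
$$\limsup_n v_n(z)\le u_t(z)\qquad\text{for every }z.\tag{3.3}$$

For $l\ge k$ and $\rho<1$, Cauchy's estimate for $P^{(k)}$ gives
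$$\frac{|P^{(l)}(z)|}{l!}\le\rho^{-(l-k)}\max_{|\zeta-z|=\rho}\frac{|P^{(k)}(\zeta)|}{k!}.$$
So for almost every $z$, all rational $\varepsilon,\gamma>0$ and all large $n$,
$$u_t(z)-\varepsilon\le\gamma\log(1/\rho)+\max_{|\zeta-z|=\rho}v_n(\zeta).$$
Hence no subsequence of $v_n$ tends to $-\infty$ locally uniformly. Let $v$ be a subharmonic subsequential limit. Apply Hartogs' lemma, let $\varepsilon,\gamma\to0$, and then let $\rho\to0$. This gives $u_t\le v$ almost everywhere. By (3.3), $v\le u_t$ almost everywhere. Therefore $v_n\to u_t$ in $L^1_{\rm loc}$.

Taking Laplacians, $\mathscr M(P_n^{(k_n)})\to\mu_t$ vaguely, so $\mu_t$ has mass at most one. By Lemma 3.3(3), the mean of $v$ on $|z|=R$ is at least $(1-t-o(1))\log R$. So $\mu_t$ has mass one, and the convergence is weak. ∎

The next lemma is the dual side of Definition 2.4. Since no closed curve stays below the level $u_\tau(0)$, some path crosses every annulus above a slightly lower level.

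**Lemma 3.4.** *Let $U(0)>-\infty$, $\tau\in(0,1)$, $0<\alpha<\beta$ and $\theta>0$. Suppose that $\mathscr M(P_n)\to\mu$, that $\kappa_n/n\to\tau$, and that $q_n$ is normalized of degree $o(n)$. For large $n$ there is a path of length at most $n^4$ in $\{\alpha\le|x|\le\beta\}$ that joins the two boundary circles, and on which*
$$\operatorname{dist}(x,\{q_nP_n=0\})\ge n^{-2},\qquad|q_nP_n(x)|\ge e^{n(u_\tau(0)-\theta)}|x|^{\kappa_n}.\tag{3.4}$$

*Proof.* Tile the plane by closed squares of side $n^{-3}$. Call a square good if (3.4) holds throughout it. Start with the squares that meet $\{|x|\le\alpha/2\}$, and repeatedly add good squares that share an edge with a square already chosen. If the union reaches $\{|x|\ge\beta\}$, a chain of $O(n^6)$ good squares contains the required path.

Suppose this fails for infinitely many $n$. The outer boundary of the union is then a Jordan polygon $\Gamma_n$ in $\{\alpha/2\le|x|\le\beta\}$ that surrounds $0$. Each of its points lies in a square that is not good.

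Let $\zeta\in\Gamma_n$ be farther than $2n^{-2}$ from all zeros of $q_nP_n$. On its square the logarithmic derivative of $q_nP_nx^{-\kappa_n}$ is $O(n^3)$, and the second inequality of (3.4) fails somewhere. Hence
$$\tfrac1n\log|q_nP_n(\zeta)|\le u_\tau(0)-\theta+\tau\log|\zeta|+o(1).\tag{3.5}$$

Pass to a subsequence along which $\Gamma_n$ converges to a compact set $\Gamma$ in the Hausdorff metric. Fix $x\in\Gamma$ and $\rho<\alpha/4$. For large $n$, the polygon $\Gamma_n$ meets each circle $|\zeta-x|=s$ with $\rho/2\le s\le\rho$. For $s$ outside a set of measure $O(1/n)$, this circle stays farther than $2n^{-2}$ from the zeros. For such $s$, circular projection and (3.5) give
$$\frac1n\sum_{q_nP_n(\xi)=0}\log\frac{\big|s-|\xi-x|\big|}{\langle\xi\rangle}\le u_\tau(0)-\theta+\tau\log(|x|+\rho)+o(1).$$
The left side is bounded above uniformly in $s$ and $n$. Averaging over $s$ and letting $n\to\infty$, we get
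$$\int K_{x,\rho}\,d\mu\le u_\tau(0)-\theta+\tau\log(|x|+\rho).$$
Let $\rho\to0$. If $\mu(\{x\})=0$, then (3.1) gives $U(x)-\tau\log|x|\le u_\tau(0)-\theta$. If $\mu(\{x\})>0$, the same holds because $U(x)=-\infty$.

By upper semicontinuity, $U(x)-\tau\log|x|<u_\tau(0)-\theta/2$ on a neighbourhood of $\Gamma$. This neighbourhood contains $\Gamma_n$ for large $n$, which contradicts the definition of $u_\tau(0)$. ∎

We now record two facts about small coefficients. Given a real number $u$, an integer $\kappa$ and a normalized $P$ of degree $n$, write
$$g(x)=e^{-nu}x^{-\kappa}P(x)=\sum_ig_ix^i,\qquad g_-=\sum_{i<0}g_ix^i,\qquad g_+=\sum_{i\ge0}g_ix^i.\tag{3.6}$$
Given $\varepsilon,\gamma>0$, fix $\alpha\in(0,\frac14]$ with $2e^{-u}(2\alpha)^\gamma\le e^{-\varepsilon}$, and put $\beta=1/\alpha$.

**Lemma 3.5.** *Suppose $|g_i|\le e^{-\varepsilon n}$ for $0\le i\le\gamma n$.*

1. *We have $|g_+|\le3e^{-\varepsilon n}$ on $|x|\le2\alpha$. If also $|g_i|\le e^{-\varepsilon n}$ for $-\gamma n\le i<0$, then $|g_-|\le3e^{-\varepsilon n}$ on $|x|\ge\beta/2$.*
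2. *Let $P=RQ$ and $\tilde P=R\tilde Q$, where $Q,\tilde Q$ are normalized of degree $d\le\gamma n$. Suppose the function $\tilde g$ attached to $\tilde P$ also has $|\tilde g_i|\le e^{-\varepsilon n}$ for $0\le i\le\gamma n$. Then $E=g_-\tilde Q-\tilde g_-Q$ is a polynomial, and $|E(x)|\le e^{-\varepsilon n}(4\langle x\rangle)^d$.*

*Proof.* For the first part, sum a geometric series over $|i|\le\gamma n$. Bound the remaining terms using $\sum|g_i|\le(2e^{-u})^n$ and the choice of $\alpha$.

For the second, $g\tilde Q=\tilde gQ$ gives $E=\tilde g_+Q-g_+\tilde Q$. The first expression for $E$ has only powers below $d$, and the second has only non-negative powers. So $E$ is a polynomial of degree less than $d$, and the second expression involves only $g_i,\tilde g_i$ with $0\le i<d$. The moduli of the coefficients of $E$ therefore sum to at most $2d\,2^{d/2}e^{-\varepsilon n}\le4^de^{-\varepsilon n}$. ∎

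### 3.3 Proof of (A1)

Decreasing $\gamma$ only enlarges $\mathcal G_n$. By Lemma 3.3(2) we may thus assume that $\tau=t+\gamma/2<1$ and $u_\tau(0)\ge u_t(0)-\varepsilon/2$. In (3.6) take $u=u_\tau(0)$ and $\kappa=k_n+\lceil\gamma n/2\rceil$. After renaming $(\varepsilon/2,\gamma/3)$ as $(\varepsilon,\gamma)$, a gap at $0$ implies
$$|g_i|\le e^{-\varepsilon n}\qquad\text{for }|i|\le\gamma n.$$
Call a polynomial with this property *flat*. We first show that $g_-$ must be large at many well separated zeros of a flat polynomial.

**Lemma 3.6.** *There are $\delta>0$ and a neighbourhood $\mathcal N$ of $\mu$ such that the following holds for large $n$. If $P$ is flat, $\mathscr M(P)\in\mathcal N$, and $\zeta_1,\dots,\zeta_d\in\mathbb C$ with $d\le3\delta n$, then $P$ has a zero $\xi$ with*
$$\alpha\le|\xi|\le\beta,\qquad|g_-(\xi)|\prod_{i\le d}\chi(\xi,\zeta_i)\ge e^{-\varepsilon n/4}.$$

*Proof.* Otherwise there is a sequence of counterexamples with $n\to\infty$, $\mathscr M(P)\to\mu$ and $d=o(n)$. Let $q$ be the normalized polynomial with zeros $\zeta_i$. Then $|q|\le e^{o(n)}$ on $|x|\le2\beta$. At every zero $\xi$ of $P$ with $\alpha/2\le|\xi|\le2\beta$,
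$$|q(\xi)g_-(\xi)|\le e^{-\varepsilon n/4+o(n)}.\tag{3.7}$$
For $\alpha\le|\xi|\le\beta$ this is our assumption. For the other zeros it follows from Lemma 3.5(1), because $g_-(\xi)=-g_+(\xi)$.

Consider the rational function
$$\Phi=q\Big(g_-'-g_-\frac{g'}g\Big)=-q\Big(g_+'-g_+\frac{g'}g\Big).$$
Away from $0$ its poles are simple and lie at zeros $\xi$ of $P$. The residue at $\xi$ is $-q(\xi)g_-(\xi)$ times the multiplicity.

Choose two circles about $0$, with radii in $[\alpha/2,3\alpha/4]$ and $[3\beta/2,2\beta]$, at distance at least $n^{-2}$ from all zeros of $P$. On them $g'/g=O(n^3)$. Use the second expression for $\Phi$ on the inner circle and the first on the outer circle. Lemma 3.5(1) and Cauchy's estimate give $|\Phi|\le e^{-\varepsilon n+o(n)}$ on both. The residue theorem between these circles, together with (3.7), now gives
$$|\Phi(x)|\le e^{-\varepsilon n/4+o(n)}$$
whenever $\alpha\le|x|\le\beta$ and $x$ is at distance at least $n^{-2}$ from the zeros of $P$.

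Take the path of Lemma 3.4 with $\theta=\varepsilon/8$. On it $|qg|\ge e^{-\varepsilon n/8}$. Since
$$\Big(\frac{g_-}{g}\Big)'=\frac{\Phi}{qg},$$
the function $g_-/g$ changes along the path by at most $n^4e^{-\varepsilon n/8+o(n)}=o(1)$.

On the other hand, $|g|\ge e^{-\varepsilon n/8-o(n)}$ at both ends. By Lemma 3.5(1), $g_-/g=1-g_+/g\to1$ at the inner end, and $g_-/g\to0$ at the outer end. This is a contradiction. ∎

Decrease $\delta$ so that $\delta\le\min\{\gamma,\frac13\}$ and $(4\langle\beta\rangle)^\delta\le e^{\varepsilon/2}$, and put $m=\lfloor\delta n\rfloor$. We drop the index $n$ from the array. Let $\xi'$ be an independent copy of the row $\xi$. Independently of both, let $j_1,\dots,j_m$ be a uniformly random sequence of distinct indices, and put $I=\{j_1,\dots,j_m\}$.

Let $g$ be attached to the polynomial $P$ with zeros $\xi$. Call $j\in I$ a *witness* if
$$\alpha\le|\xi_j|\le\beta,\qquad|g_-(\xi_j)|\prod_{i\in I\setminus\{j\}}\chi(\xi_j,\xi_i')\ge e^{-\varepsilon n/4},\qquad\chi(\xi_j,\xi_j')\ge r_n.\tag{3.8}$$
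Let $Z$ be the number of witnesses. Let $\mathcal F\supset\mathcal G_n$ be the event that $P$ is flat and $\mathscr M(P)\in\mathcal N$.

**Lemma 3.7.** *For large $n$, we have $\mathbb E[Z\mid\xi]\ge\frac mn\Lambda_n(\delta)$ on $\mathcal F$.*

*Proof.* Condition on $\xi$, on $I'=\{j_1,\dots,j_{m-1}\}$, and on $\xi_i'$ for $i\in I'$. Let $G$ be the set of $j\notin I'$ that satisfy the first two conditions of (3.8) with $I=I'\cup\{j\}$.

Suppose $|G|<\delta n$. Apply Lemma 3.6 to the points $\xi_j$ for $j\in G\cup I'$, together with $\xi_i'$ for $i\in I'$. The zero it provides has its index outside $G\cup I'$, since otherwise the product would vanish. But $\chi\le1$, so that index belongs to $G$. This contradiction shows $|G|\ge\delta n$.

By admissibility, $j_m$ is a witness with conditional probability at least $\frac1n\sum_{j\in G}p_{n,j}\ge\Lambda_n(\delta)/n$. By symmetry, the same bound holds for each of $j_1,\dots,j_m$ given $\xi$. ∎

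**Lemma 3.8.** *For large $n$, we have $\mathbb E[\mathbf 1_{\mathcal F}2^Z]\le1$.*

*Proof.* Suppose $\mathcal F$ holds. Exchange $\xi_i$ and $\xi_i'$ for all $i$ in a set $J\subset I$ that contains a witness $j$. We claim that the new polynomial is not flat.

If it were, apply Lemma 3.5(2), where $Q$ and $\tilde Q$ have the zeros $\xi_i$ and $\xi_i'$, $i\in J$. Since $Q(\xi_j)=0$, we would get
$$r_ne^{-\varepsilon n/4}\le|g_-(\xi_j)\tilde Q(\xi_j)|\le e^{-\varepsilon n}(4\langle\beta\rangle)^m\le e^{-\varepsilon n/2}.$$
This is false for large $n$, because $H_n\to\infty$.

Now fix $(\xi,\xi',I)$, and consider the $2^m$ configurations obtained by exchanging over subsets of $I$. Among those in $\mathcal F$, if there are any, choose one with the largest number $Z_*$ of witnesses. By the claim, at most $2^{m-Z_*}$ of the configurations lie in $\mathcal F$. So the average of $\mathbf 1_{\mathcal F}2^Z$ over all of them is at most $1$. The law of $(\xi,\xi',I)$ is invariant under these exchanges, and the lemma follows. ∎

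By Jensen's inequality and the last two lemmas,
$$1\ge\mathbb E\big[\mathbf 1_{\mathcal F}\,2^{\mathbb E[Z\mid\xi]}\big]\ge\Pr(\mathcal F)\,2^{m\Lambda_n(\delta)/n}.$$
This proves (A1).

### 3.4 Proof of (A2)

Here $t=0$. We drop the index $n$, and we may assume $W\ge1$. In (3.6) take $u=U(0)$ and $\kappa=k$. A gap at $0$ means that $|g_i|\le e^{-\varepsilon n}$ for $0\le i\le\gamma n$. The function $A=x^kg_-$ is a polynomial of degree less than $k$.

By Jensen's formula we can choose $\mathcal N$ so that $\mathscr M(P)\in\mathcal N$ implies $\max_{|x|=\alpha}|P|\ge e^{n(U(0)-\varepsilon/4)}$. Lemma 3.5(1) then shows that, on $\mathcal G_n$ and for large $n$,
$$\max_{|x|\le1}|A(x)|\ge e^{-\varepsilon n/2}.\tag{3.9}$$

We first reduce to fair coin tosses. Take a maximal $r/8$-separated set for $\chi$, and select a subset $S$ of it by fair coins. Colour $x$ *blue* if $|x|\le2/r$ and $\chi(x,S)<r/8$. Colour it *red* if $\chi(x,S)\ge r/4$. Red and blue points are at distance at least $r/8$.

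If $\chi(x,y)\ge r$, then one of the two points, say $y$, has modulus at most $2/r$. A ball of radius $r/4$ contains a bounded number of net points. So $x$ is red and $y$ is blue with probability at least an absolute constant $c_0$.

Let $\xi'$ be an independent copy of $\xi$. Let $N$ count the pairs $\{\xi_j,\xi_j'\}$ with one point of each colour. By averaging, we can fix $S$ so that $\mathbb EN\ge c_0V$. By Chebyshev's inequality, $N\ge c_0V/2$ outside an event of probability at most $4/(c_0V)$.

Condition on all the unordered pairs, and on $\xi_j$ for the pairs not counted by $N$. The set $X$ of the remaining indices at which $\xi_j$ is blue is a uniformly random subset of an $N$-element set.

**Lemma 3.9.** *There is $c_1>0$ such that, for large $n$ and $L=\lfloor c_1W\rfloor$, no two sets $X\subset\tilde X$ with $k\le|\tilde X\setminus X|\le L$ both give outcomes in $\mathcal G_n$.*

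*Proof.* Suppose they do. Apply Lemma 3.5(2) with $d=|\tilde X\setminus X|$, noting that $d\le c_1\sqrt n\le\gamma n$. The zeros of $Q$ are red and those of $\tilde Q$ are blue. Put
$$f=-x^kE/Q=\tilde A-A\tilde Q/Q.$$
Choose $k$ zeros $x_1,\dots,x_k$ of $\tilde Q$, respecting multiplicities. Then $\tilde A$ is the Hermite interpolant of $f$ at these nodes, so
$$\tilde A(x)=\sum_{l=1}^k\frac{(x-x_1)\cdots(x-x_{l-1})}{2\pi\mathrm i}\oint\frac{f(\zeta)\,d\zeta}{(\zeta-x_1)\cdots(\zeta-x_l)}.$$
We integrate over the boundary of the union of the discs $|\zeta-x_l|\le r/16$. On this union $|\zeta|\le3/r$ and $|Q(\zeta)|\ge(r/16)^d$.

Since $k\le d\le L$ and $r\le\frac1{10}$, we obtain
$$\max_{|x|\le1}|\tilde A(x)|\le e^{-\varepsilon n}r^{-C_1L}$$
with $C_1$ absolute. For $c_1=\varepsilon/(4C_1)$ the right side is at most $e^{-3\varepsilon n/4}$, because $W\le H$. This contradicts (3.9). ∎

Generate $X$ by choosing a uniformly random maximal chain of subsets and an independent $\mathrm{Bin}(N,\frac12)$ level on it. Split the levels into blocks of $L+1$ consecutive ones. By Lemma 3.9, at most $k$ levels in each block give outcomes in $\mathcal G_n$.

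The binomial weights are unimodal and at most $N^{-1/2}$. Apart from the three central blocks, the largest weight in a block is at most the average weight in the next block towards the mode. So the block maxima sum to at most $3N^{-1/2}+(L+1)^{-1}$. Therefore
$$\Pr(\mathcal G_n)\le\frac4{c_0V}+k\Big(\frac3{\sqrt{c_0V/2}}+\frac1{c_1W}\Big)\le\frac{Ck}W.$$
This proves (A2), and with it parts (a) and (b) of Theorem 2.8.

## 4. Examples

### 4.1 Proof of Theorem 2.8 (c)

If (C) fails, then along a subsequence either $H_n\le C$, or $\Lambda_n(\delta)\le C$ and $W_n\le Ck_n$ for some $\delta$. We may decrease $\delta$ and pass to further subsequences. We drop the index $n$.

Each zero will either be a fair sign $\pm1$, or equal $a_j$ with probability $1-p_j$ and $b_j$ with probability $p_j$, where $\chi(a_j,b_j)\ge2r$. Both choices are admissible. The rows outside the subsequence consist of fair signs.

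**Case 1: $H\le C$.** Take $a_j=e^{2\pi\mathrm ij/n}$ and $b_j=(1+8r)a_j$, so that $\mu$ is uniform on the unit circle. Take $P$ monic. Since $r\le e^{-n/C}$, we have $|P(x)-(x^n-1)|\le e^{-cn}$ for $|x|\le1-1/n$. Hence, on $|z|=\rho<1$,
$$\Big|\frac{P^{(k)}(z)}{k!}-\binom nkz^{n-k}\Big|\le e^{-cn}(1-\rho-1/n)^{-k}.$$
The limit of $\frac1n\log\big[\binom nk\rho^{n-k}(1-\rho)^k\big]$ tends to $0$ as $\rho\uparrow1-t$. So for some $\rho<1-t$, Rouché's theorem places all zeros of $P^{(k)}$ in $|z|<\rho$ for large $n$. By Example 2.6 when $t>0$, and trivially when $t=0$, the limit is not $\mu_t$.

In the two remaining cases $\Lambda(\delta)\le C$. We construct a polynomial $R$ of degree at most $\lceil\delta n\rceil$. Its zeros are the $a_j$ for the $\deg R$ indices with the smallest $p_j$, and for these indices we choose $b_j=\pm1$ with $\chi(a_j,b_j)\ge\frac12$. With probability at least $4^{-C}$, all these zeros take the value $a_j$. On that event $P$ is a constant multiple of $QR$, where $Q$ is the monic polynomial formed from the other $N=n-\deg R$ zeros.

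The measures $\mathbb E\,\mathscr M(P)$ will be tight. By independence, $\mathscr M(P)$ then converges in probability to some $\mu$ along a subsequence.

**Case 2: $t=0$ and $W\le Ck$.** Let $M=\lceil\delta n\rceil$ and $N=n-M$. We first find a deterministic monic $B$ with zeros in $\{1,-1\}$ such that, with probability bounded below,
$$Q/B=A+O(e^{-cn}),\qquad|Q/B|=e^{o(n)}\qquad\text{on }|x|\le\tfrac12,\tag{4.1}$$
where $A$ is a polynomial of degree less than $k$.

If $\sqrt V\le Ck$, give the zeros of $Q$ the values $a_j=1$ and $b_j=-1$. The number $X$ of zeros at $-1$ has variance at most $C^2k^2$. By Chebyshev's inequality there is $i\in[0,N-k+1]$ with $\Pr(i\le X<i+k)\ge c$. On this event $B=(x+1)^i(x-1)^{N-k+1-i}$ divides $Q$, and (4.1) holds.

If $H\le Ck$, take $a_j=1$, $b_j=1+8r$ and $B=(x-1)^{N-k+1}$. Then
$$Q/B=(x-1)^{k-1}\prod_j\Big(1-\frac{\xi_j-1}{x-1}\Big).$$
Here $r\le e^{-n/(Ck)}\to0$. On $|x|\le\frac12$, the negative powers of $x-1$ contribute at most
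$$\sum_{l\ge k}\frac{(16rn)^l}{l!}\le2\Big(\frac{16ern}k\Big)^k\le e^{-n/C+o(n)}.$$
So (4.1) holds again.

The Taylor coefficients of $1/B$ satisfy $|c_l|\le2^{n+l}$. Put
$$R=\sum_{l<M}c_lx^l+(\lambda x)^M,\qquad\lambda=2^{2+1/\delta}.$$
The last term dominates on $|x|\ge1$, so the zeros of $R$ lie in the unit disc. Also $|BR-1|\le2^{n+1}(\lambda|x|)^M$ for $|x|\le\frac14$. Hence, for a small fixed $\rho$, we have $QR=A+O(e^{-c'n})$ and $|QR|=e^{o(n)}$ on $|x|\le2\rho$.

Thus, with probability bounded below, $|P^{(k)}/(k!P)|\le e^{-c'n+o(n)}$ on $|x|=\rho$. With $\psi(\zeta)=\log\max\{\rho,|\zeta|\}$, Jensen's formula gives
$$\int\psi\,d\mathscr M(P^{(k)})-\int\psi\,d\mathscr M(P)\le-c'+o(1).$$
By the Gauss–Lucas theorem both measures are supported in $|x|\le2$. So they cannot both converge to $\mu=\mu_0$ in probability.

**Case 3: $t>0$.** Assume $\delta<\min\{t,1-t\}$. Put $M=\lfloor\delta n/2\rfloor$ and $N=n-2M$, and let the zeros of $Q$ be fair signs. With $h=\lfloor N/2-n^{2/3}\rfloor$, we have with probability tending to one
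$$Q=(x^2-1)^hA,\qquad\deg A\le2n^{2/3}+2,$$
for some polynomial $A$. Put $d=h+M$, $l_0=\lfloor k/2-2n^{2/3}\rfloor$, $G=\{l_0+1,\dots,l_0+M\}$ and $S=\{0,\dots,d\}\setminus G$. Define
$$T(y)=\sum_{l\in S}\frac{y^l}{\prod_{l'\in S\setminus\{l\}}(l-l')}.$$
For $j<h$, the number $T^{(j)}(1)$ is a divided difference of order $h$ of a polynomial of degree $j$, so it vanishes. Hence $T(x^2)=(x^2-1)^hR(x)$ with $\deg R=2M$.

The ratio of the coefficient of $y^l$ in $T$ to the leading coefficient has modulus
$$\binom dl\prod_{l'\in G}\frac{|l-l'|}{d-l'}=e^{O(n)}.$$
By Jensen's formula, the sum of $\log_+|\zeta|$ over the zeros of $R$ is $O(n)$. This gives tightness.

The polynomial $QR=A(x)T(x^2)$ has no terms with degree in $[k,2l_0+2M]$. So with probability bounded below, $P^{(k)}$ has $\delta n-o(n)$ zeros at the origin.

On the other hand, $\mu(|x|<1)\le\delta<t$. So $\bar U(z,\rho)\ge\delta\log\rho-O(1)$ for $|z|\le\frac12$ and $\rho\le1$. By Lemma 3.3(1), $u_t$ is bounded below near $0$, and hence $\mu_t(\{0\})=0$. Therefore $\mathscr M(P^{(k)})$ does not converge to $\mu_t$ in probability. ∎

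### 4.2 Almost sure convergence can fail in Theorem 2.1

**Proposition 4.1.** *There are bounded sequences satisfying the hypotheses of Theorem 2.1 for which $\mathscr M(P_n')\not\to\mu$ for every outcome of the coin tosses.*

*Proof.* Let $J=\{2^{\nu^2}:\nu\ge1\}$, and put $a_j=2$, $b_j=-2$ for $j\in J$. There are $N_m=\lfloor\sqrt m\rfloor$ elements of $J$ up to $2^m$. Define
$$B_m=(1-x/2)^{i_m}(1+x/2)^{N_m-i_m},\qquad i_m=\min\{m-N_m^2,N_m\}.$$
While $N_m=\nu$, the exponent $i_m$ takes every value $0,\dots,\nu$. So for every outcome there are infinitely many $m$ with
$$B_m=\prod_{j\in J,\ j\le2^m}(1-x/\xi_j).\tag{4.2}$$

We construct polynomials $R_m$ of degree $2^m-N_m$ with $R_m(0)=1$, and radii $\rho_m\le1$, such that $|B_mR_m-1|\le\frac12$ on $|x|\le\rho_m$. Start at a large $m$ with a power of $1-x$ and a small radius.

Given $R_m$, the function $f=1/(B_{m+1}R_m)=\sum f_lx^l$ satisfies $|f|^{\pm1}\le\Theta=2\cdot3^{m+1}$ on $|x|\le\rho_m$. Let $M=2^m-(N_{m+1}-N_m)$, and put
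$$F_m=\sum_{l<M}f_lx^l+\Theta(x/\rho_m)^M,\qquad R_{m+1}=R_mF_m,\qquad\rho_{m+1}=(1-2^{-m/2})\rho_m.$$
Then $B_{m+1}R_{m+1}-1$ vanishes to order at least $M$ at $0$. On $|x|\le\rho_{m+1}$ its modulus is at most $2\Theta^22^{m/2}(1-2^{-m/2})^M\le\frac12$. The radii decrease to some $\rho>0$.

The polynomial $F_m(\rho_mx)$ has constant term $1$, leading coefficient $\Theta=e^{o(M)}$, and all coefficients at most $\Theta$ in modulus. So its zeros $\zeta$ lie in $|x|<2$, and Jensen's formula gives $\sum\big|\log|\zeta|\big|=o(M)$. The Erdős–Turán inequality [ET50] bounds the squared angular discrepancy of the zeros of $\sum_{l\le M}c_lx^l$ by $\frac CM\log\big(\sum|c_l|/\sqrt{|c_0c_M|}\big)$, which here is $o(1)$. Hence $\mathscr M(F_m)$ converges to the uniform measure $\mu$ on $|x|=\rho$.

List the zeros of $F_m$ by increasing argument, and regroup them by the residue of their rank modulo $\lfloor\sqrt M\rfloor$. Every initial segment of the new list is equidistributed up to an error of $o(M)$ points. Use this list as the values $a_j=b_j$ for $j\in(2^m,2^{m+1}]\setminus J$, and use the zeros of the first $R_m$ for the earlier indices outside $J$. Both sequences are then bounded and $\mu$-distributed.

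Whenever (4.2) holds, $P_{2^m}$ is a constant multiple of $B_mR_m$. So $P_{2^m}'$ has at least $2^{m-1}-2$ zeros at the origin, while $\mu(\{0\})=0$. ∎
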